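\documentclass[reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\sub}{\mathrm{sub}}
\newcommand{\quo}{\mathrm{quo}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Free Pro-$p$ Extensions of Cyclotomic Fields via Beilinson--Kato Elements}
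\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the free pro-$p$ extensions of the fields in a cyclotomic tower, for an irregular prime $p$. Using Kato's explicit reciprocity law, we show that a cup product in the Iwasawa cohomology of $\Q$ is nonzero, with no assumption on the zeros of the $p$-adic zeta function or on the class groups of real cyclotomic fields. We deduce that the largest rank of a free pro-$p$ extension falls short of $r_2+1$ by an amount that grows linearly with the degree. In particular, $\Q(\mu_p)$ has a free pro-$p$ extension of rank $(p+1)/2$ if and only if $p$ is regular.
\end{abstract}

\section{Introduction}

Let $p$ be an odd prime, and let $K$ be a number field with $r_2(K)$ complex places. Leopoldt's conjecture predicts that $K$ has exactly $r_2(K)+1$ independent $\Z_p$-extensions. A non-abelian counterpart of this number, studied by Yamagishi \cite{Yam}, is the largest integer $\rho(K)$ such that the free pro-$p$ group of rank $\rho(K)$ is a Galois group over $K$. Whenever Leopoldt's conjecture holds, as it does for abelian fields \cite{Bru}, we have
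\[
\rho(K)\le r_2(K)+1,
\]
and it is natural to ask when this is an equality.

The basic case is $K=\Q(\mu_p)$. If $p$ is regular, the maximal pro-$p$ extension of $K$ unramified outside $p$ is itself free of rank $(p+1)/2$, by Shafarevich's formulas for generators and relations \cite[Ch.~X]{NSW}, and equality holds. If $p$ is irregular, equality is expected to fail. The main evidence is the following.

\begin{theorem}[McCallum \cite{McC}; see also Lannuzel--Nguyen Quang Do \cite{LN}]
\label{th:mccallum}
Let $p$ be irregular, and suppose that Greenberg's pseudo-nullity conjecture holds for $\Q(\mu_p)$. Then $\Q(\mu_p)$ has no free pro-$p$ extension of rank $(p+1)/2$.
\end{theorem}

Greenberg's conjecture has been verified for various primes by computing cup products of cyclotomic units, beginning with the work of McCallum and Sharifi \cite{MS}. In this paper we prove the conclusion of Theorem~\ref{th:mccallum} for every irregular prime.

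\begin{corollary}
\label{co:main}
Let $p$ be an odd prime and $n\ge1$. The field $\Q(\mu_{p^n})$ has a free pro-$p$ extension of rank $r_2+1$ if and only if $p$ is regular. If $p$ is irregular, then $\rho(K)\le r_2(K)$ for every number field $K\supseteq\Q(\mu_p)$ that satisfies Leopoldt's conjecture at $p$, and in particular for every such $K$ that is abelian over $\Q$.
\end{corollary}

The corollary comes from a quantitative statement, which holds over an arbitrary number field.

\begin{theorem}
\label{th:main}
Let $p$ be an irregular prime, let $K$ be a number field, and put $K_n=K(\mu_{p^n})$. There is a constant $C$, depending on $K$ and $p$, such that for all $n\ge1$,
\[
\rho(K_n)\le r_2(K_n)-\tfrac12\,p^{n-1}+C .
\]
\end{theorem}

\begin{remark}
The closest earlier work is that of Fukaya and Kato \cite{FK} on the conjectures of Sharifi \cite{Sha}, which compare cup products of cyclotomic units with modular symbols modulo the Eisenstein ideal. Fukaya and Kato prove the predicted identity after multiplying it by the derivative of the Kubota--Leopoldt $p$-adic $L$-function. This shows that the cup products are nonzero when that function has only simple zeros, as it does in all cases that have been computed. At a multiple zero, the derivative might annihilate the modules involved.

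The idea of reducing Beilinson--Kato elements modulo the Eisenstein ideal is theirs, and we use their reciprocity law. We apply it to the zeta elements of the opposite sign, and we ask only for nonvanishing. No derivative then appears.
\end{remark}

\begin{remark}
We do not determine $\rho(K_n)$, and we do not claim that the coefficient $\frac12$ is optimal. In Corollary~\ref{co:main}, Leopoldt's conjecture serves only to place the cyclotomic $\Z_p$-extension inside the free extension; see Corollary~\ref{co:cyclotomic}.
\end{remark}

In \S\ref{s:sketch}, we outline the method and state the nonvanishing theorem on which it rests. In \S\ref{s:iwasawa}, we collect some facts about Iwasawa cohomology. In \S\ref{s:modular}, we recall the results we need on modular curves and show that certain zeta elements survive modulo an Eisenstein prime. We prove the nonvanishing theorem in \S\ref{s:proof}, and in \S\ref{s:bounds} we turn it into a lower bound for the rank of a bilinear form attached to $K_n$. Finally, in \S\ref{s:application}, we deduce Theorem~\ref{th:main} and Corollary~\ref{co:main}.

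\section{A sketch of the method}
\label{s:sketch}

A free pro-$p$ group has no cohomology in degree two. The characters of a Galois group that factor through a free quotient therefore form an isotropic submodule for the cup product. To bound the rank of such a quotient, it is enough to show that the cup product has large rank. This is a familiar obstruction (cf.\ \cite{Yam,MS}); the difficulty is to show that the cup product is nonzero at all.

We do this at the top of the cyclotomic tower. Let $G$ be the Galois group of the maximal extension of $\Q$ unramified outside $p$ and $\infty$, and let $G_p$ be the absolute Galois group of $\Q_p$. Write
\[
\Gamma=\Gal(\Q(\mu_{p^\infty})/\Q)=\Delta\times\Gamma_1,\qquad |\Delta|=p-1,\quad \Gamma_1\cong\Z_p,
\]
and let $\chi\colon\Gamma\to\Z_p^\times$ be the cyclotomic character, which we use to identify these two groups. For a finite extension $E/\Q_p$ with ring of integers $\OO$ and uniformizer $\varpi$, put $\Lambda=\OO[[\Gamma_1]]$. Let $\KK$ be the fraction field of $\Lambda$, and let $\Psi\colon G\to\Gamma_1\subset\Lambda^\times$ be the tautological character.

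If $\alpha,\alpha'\colon\Gamma\to\OO^\times$ are continuous characters, multiplication in $\Lambda$ gives a cup product
\[
H^1(G,\Lambda(\alpha\Psi^{-1}))\times H^1(G,\Lambda(\alpha'\Psi))\longrightarrow
H^2(G,\Lambda(\alpha\alpha'))=H^2(G,\OO(\alpha\alpha'))\otimes_\OO\Lambda .
\]

\begin{theorem}
\label{th:cup}
Let $p$ be irregular. There are a finite extension $E/\Q_p$, characters $\alpha,\alpha'\colon\Gamma\to\OO^\times$, and classes
\[
x\in H^1(G,\Lambda(\alpha\Psi^{-1})),\qquad x'\in H^1(G,\Lambda(\alpha'\Psi))
\]
such that $x\cup x'$ is not $\Lambda$-torsion.
\end{theorem}

Since $p$ is irregular, a cuspidal Hida family meets an Eisenstein family. At a point of intersection, the cohomology of the modular curves gives an extension of characters which splits over $G_p$. We will find a zeta element whose localization has a nonzero component in the subrepresentation, in a parity where that subrepresentation has no global Iwasawa cohomology. This is possible only if the image $x$ of the zeta element in the quotient pairs nontrivially with a system $x'$ of cyclotomic units.

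A nonzero power series has finite Weierstrass degree. Theorem~\ref{th:cup} therefore gives a cup product of rank at least $p^{n-1}-O(1)$ over $K_n$, and this leads to Theorem~\ref{th:main}.

\section{Generalities on Iwasawa cohomology}
\label{s:iwasawa}

Cohomology with coefficients in a $\KK$-vector space will always mean the continuous cohomology of the evident $\Lambda$-lattice, tensored with $\KK$.

\begin{lemma}
\label{le:standard}
Let $\eta\colon\Gamma\to\OO^\times$ be a continuous character.
\begin{enumerate}
\item The spaces $H^1(G_p,\KK(\eta^{-1}\chi\Psi^{-1}))$ and $H^1(G_p,\KK(\eta\Psi))$ have dimension one, and the cup product pairs them perfectly into $H^2(G_p,\KK(\chi))=\KK$.
\item If $\eta$ is odd, the restriction map $H^1(G,\KK(\eta\Psi))\to H^1(G_p,\KK(\eta\Psi))$ is surjective.
\item If $\eta$ has finite order, then $H^2(G,E(\eta\chi))=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
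The local groups $H^0$ and $H^2$ of both modules in (1) vanish over $\KK$. The assertion thus follows from the local Euler characteristic formula and Tate duality, applied to a general specialization of $\Lambda$.

For (2), the module $\Lambda(\eta\Psi)$ is, after an automorphism of $\Lambda$, a component of $\OO[[\Gamma]](1)$. By Shapiro's lemma and Kummer theory, its local $H^1$ is a component of the inverse limit of the $p$-completions of the groups $\Q_p(\mu_{p^n})^\times$. It is an even component, because $\eta$ is odd. The system $(1-\zeta_{p^n})_n$ is a global class. It is non-torsion in every even component, since the Coleman map sends it to the Kubota--Leopoldt $p$-adic $L$-function \cite[Ch.~13]{Was}.

For (3), the class group of $\Q(\mu_{p^n})$ is finite and there is only one prime above $p$. Hence $H^2(\Z[\mu_{p^n},1/p],\Q_p(1))=0$, and we conclude by restriction and corestriction.
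\end{proof}

Now let $\hh$ be a complete local Noetherian $\Z_p$-algebra with finite residue field. For a finitely generated $\hh$-module $M$ with a continuous linear action of $G_p$, put
\[
H^i_\Iw(G_p,M)=H^i(G_p,M\mathbin{\hat\otimes}\Z_p[[\Gamma]]),
\]
where $G_p$ acts on $\Z_p[[\Gamma]]$ by the inverse of the tautological character. We define $H^i_\Iw(G,M)$ in the same way. Let $\pp$ be a prime of $\hh$ whose residue field $E$ is a finite extension of $\Q_p$. A character $\delta$ of $\Delta$ determines a homomorphism $\hh[[\Gamma]]\to\Lambda\subset\KK$.

\begin{lemma}
\label{le:basechange}
The natural map
\[
H^1_\Iw(G_p,M)\otimes_{\hh[[\Gamma]]}\KK\longrightarrow
H^1\bigl(G_p,(M\otimes_\hh E)\otimes_E\KK(\delta^{-1}\Psi^{-1})\bigr)
\]
is an isomorphism.
\end{lemma}

\begin{proof}
Let $\PP$ be the kernel of $\hh[[\Gamma]]\to\KK$; its residue field is $\KK$. For every $M$ as above, $H^0_\Iw(G_p,M)=0$, and $H^2_\Iw(G_p,M)$ is finitely generated over $\hh$ by local duality. The latter module is therefore killed by a monic polynomial in a generator of $\Gamma_1$. Such a polynomial does not lie in $\PP$, so the functor $M\mapsto H^1_\Iw(G_p,M)_\PP$ is exact. Apply it to the sequence $M^r\to M\to M/\pp M\to0$ given by a set of generators of $\pp$.
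\end{proof}

\section{Modular symbols and zeta elements}
\label{s:modular}

\subsection{The Eisenstein component}

From now on $p$ is irregular. Fix an even integer $k$ with $2\le k\le p-3$ such that $p$ divides the Bernoulli number $B_k$. Let $\hh$ be the corresponding Eisenstein local component of Hida's ordinary cuspidal Hecke algebra of tame level one. It is finite and flat over the weight algebra $\Lambda_w\cong\Z_p[[T]]$. Let $I\subset\hh$ be the Eisenstein ideal, let $S=\Hom_{\Lambda_w}(\hh,\Lambda_w)$ be the module of $\Lambda_w$-adic cusp forms, and let $H$ be the $\hh$-component of
\[
\varprojlim_r H^1_{\text{\'et}}(X_1(p^r)_{\bar\Q},\Z_p).
\]
As a module, we identify $H$ by Poincar\'e duality with a summand of $\varprojlim_r H_1(X_1(p^r)(\mathbb{C}),\Z_p)$, on which the usual Hecke operators act. Write $H^\pm$ for the eigenspaces of complex conjugation on homology.

\begin{theorem}[Mazur--Wiles \cite{MW}, Ohta \cite{Oh1,Oh2}; see {\cite[\S\S1, 6]{FK}}]
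\label{th:ohta}
The following hold.
\begin{enumerate}
\item We have $\hh/I\cong\Lambda_w/(\xi)$, where the non-unit $\xi$ is the Kubota--Leopoldt power series attached to $k$.
\item There is a perfect pairing $(\ ,\ )\colon H\times H\to\Lambda_w$ for which $\hh$ is self-adjoint and $H^+$, $H^-$ are dual to one another. One of $H^+$, $H^-$ is free of rank one over $\hh$.
\item There are exact sequences
\[
0\to H_\sub\to H\to H_\quo\to0,\qquad 0\to P\to H/IH\to Q\to0
\]
of $\hh[G_p]$-modules and $\hh[G]$-modules respectively. The module $H_\sub$ is free of rank one over $\hh$, and the induced maps $H_\sub/IH_\sub\to Q$ and $P\to H_\quo/IH_\quo$ are isomorphisms. The group $G$ acts on $P$ and $Q$ through $(\hh/I)^\times$-valued characters of $\Gamma$.
\end{enumerate}
\end{theorem}

By the Ferrero--Washington theorem \cite{FW}, $p$ does not divide $\xi$, so $\hh/I$ is a nonzero finite flat $\Z_p$-algebra. We fix a prime $\pp$ of $\hh$ that is minimal over $I$, and take $E$ to be its residue field.

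For $\gamma,h\in H$, let $\langle\gamma,h\rangle\in S$ be the functional $t\mapsto(\gamma,th)$. This pairing is $\hh$-bilinear. If $\gamma_0$ generates the free eigenspace, then pairing with $\gamma_0$, in either order, maps the other eigenspace isomorphically onto $S$. Since $S$ is a faithful $\hh$-module, $S\otimes_\hh E\ne0$. We conclude that
\begin{equation}
\label{eq:pairing}
\text{for each sign, the image of $\langle H,H^\pm\rangle$ in $S\otimes_\hh E$ is nonzero.}
\end{equation}

\subsection{The Mazur--Kitagawa measure}

Let $e$ denote the projector onto our ordinary Eisenstein component, acting on homology relative to the cusps. The operator $U_p$ is topologically nilpotent on the span of the cusps whose denominator is divisible by $p$, including $\infty$. Hence $e\{\infty,a/p^j\}$ has zero boundary when $j\ge1$ and $p\nmid a$, and it defines an element of $H$. The Mazur--Kitagawa $p$-adic $L$-function \cite{Kit} is the $H$-valued measure $\LL$ on $\Z_p^\times$ given by
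\[
\LL(a+p^j\Z_p)=U_p^{-j}\,e\{\infty,a/p^j\}.
\]
Complex conjugation sends $\{\infty,a/p^j\}$ to $\{\infty,-a/p^j\}$. Thus the even and odd parts $\LL^\pm$ of this measure are its projections to $H^\pm$.

The next lemma is a consequence of Manin's presentation of homology \cite{Man}, of a kind used in \cite{Sha,FK}. We include the proof because the nonvanishing ultimately comes from it.

\begin{lemma}
\label{le:manin}
The values of $\LL^\pm$ generate $H^\pm$ over $\hh$.
\end{lemma}

\begin{proof}
The homology of $X_1(p^r)$ relative to the cusps is generated by the paths $g\{0,\infty\}$ with $g\in\mathrm{SL}_2(\Z)$. The class of such a path depends only on the bottom row of $g$ modulo $p^r$. One entry of that row is prime to $p$. Up to sign and a diamond operator, we may therefore assume that the row is $(1,v)$, and the path is then $\{-1/v,0\}$. Applying the Atkin--Lehner automorphism $z\mapsto-1/(p^rz)$, we find that relative homology is generated, over the ring of diamond operators, by the paths $\{\infty,v/p^r\}$ with $0\le v<p^r$.

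Write a class in $H_1(X_1(p^r)(\mathbb{C}),\Z_p)$ as $c+D\{\infty,0\}$, where $D\in\Z_p[(\Z/p^r)^\times/\pm1]$ and $c$ involves only paths with $v\ne0$. The diamond operators permute the cusps with denominator prime to $p$ simply transitively, and the boundary of $c$ involves none of these cusps. Since the total boundary is zero, $D=0$.

Applying $e$, we see that the values of $\LL$ generate the image of $H$ at every finite level. Submodules of $H$ are closed, so these values generate $H$. Now project to $H^\pm$.
\end{proof}

\subsection{Zeta elements at the Eisenstein prime}

We use Kato's zeta elements and explicit reciprocity law \cite{Kato}, in the two-variable form due to Fukaya and Kato. We state the result in a way that does not depend on the normalization of Tate twists or of the cyclotomic variable.

\begin{theorem}[Kato \cite{Kato}; Fukaya--Kato {\cite[\S\S3--4]{FK}}; see also \cite{FKS}]
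\label{th:kato}
There exist
\begin{itemize}
\item an $\hh[[\Gamma]]$-linear map $\Col\colon H^1_\Iw(G_p,H_\quo)\to S\mathbin{\hat\otimes}\Z_p[[\Gamma]]$;
\item an element $\nu\in\hh[[\Gamma]]$ whose image in $(\hh/I)[[\Gamma]]$ is not a zero-divisor; and
\item an automorphism $\tau$ of $\Z_p[[\Gamma]]$ of the form $[a]\mapsto a^j[a^{\pm1}]$, with $j\in\Z$,
\end{itemize}
with the following property. For every $\gamma\in H$ there is a class $z(\gamma)\in H^1_\Iw(G,H)$ whose image $z(\gamma)_\quo$ in $H^1_\Iw(G_p,H_\quo)$ satisfies
\[
\Col\bigl(z(\gamma)_\quo\bigr)=\nu\cdot\tau\bigl(\langle\gamma,\LL\rangle\bigr).
\]
\end{theorem}

Here $\Col$ comes from the Coleman map of the unramified module $H_\quo(1)$ and from Ohta's $\Lambda$-adic Eichler--Shimura isomorphism. The factor $\nu$ clears the pole of the Coleman map and the denominators of the zeta elements.

\begin{lemma}
\label{le:survive}
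For each parity, there are a character $\delta$ of $\Delta$ of that parity and an element $\gamma\in H$ such that $z(\gamma)$ has nonzero image in
\[
H^1\bigl(G_p,(H_\quo\otimes_\hh E)\otimes_E\KK(\delta^{-1}\Psi^{-1})\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:pairing} and Lemma~\ref{le:manin}, for each sign we can choose $\gamma$ such that $\langle\gamma,\LL^\pm\rangle$ is nonzero as a measure with values in $S\otimes_\hh E$. The measure $\langle\gamma,\LL\rangle$ then has a nonzero component at some character of $\Delta$ of that sign. The automorphism $\tau$ permutes the components, and either preserves all parities or reverses all of them. So for each parity we obtain $\gamma$ and $\delta$ such that $\tau(\langle\gamma,\LL\rangle)$ has nonzero image in $S\otimes_\hh\KK$, under the map $\hh[[\Gamma]]\to\KK$ attached to $\delta$.

The kernel of this map is a minimal prime over $I\hh[[\Gamma]]$, so it does not contain $\nu$. Theorem~\ref{th:kato} now shows that $z(\gamma)_\quo$ is nonzero in $H^1_\Iw(G_p,H_\quo)\otimes_{\hh[[\Gamma]]}\KK$. The result follows from Lemma~\ref{le:basechange}.
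\end{proof}

\section{Proof of Theorem~\ref{th:cup}}
\label{s:proof}

By Theorem~\ref{th:ohta}(3), the sequence $0\to P\to H/IH\to Q\to0$ splits over $G_p$, and the resulting projection onto $P$ is identified with the map to $H_\quo/IH_\quo$. In particular, the sequence stays exact after tensoring with $E$. Let $\psi_P,\psi_Q\colon\Gamma\to\OO^\times$ be the characters by which $G$ acts on $P\otimes_\hh E$ and $Q\otimes_\hh E$.

Apply Lemma~\ref{le:survive}, choosing the parity so that $\psi_P\delta^{-1}$ is even. We may choose a linear form $P\otimes_\hh E\to E$ under which the local class of that lemma remains nonzero. Since $G$ acts on $P\otimes_\hh E$ by scalars, we can push out along this form. We obtain an exact sequence of representations of $G$,
\begin{equation}
\label{eq:extension}
0\to E(\psi_P)\to V\to E(\psi_Q)\to0,
\end{equation}
a $G_p$-equivariant retraction $\pi\colon V\to E(\psi_P)$, and a class
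\[
y\in H^1\bigl(G,V\otimes_E\KK(\delta^{-1}\Psi^{-1})\bigr)
\quad\text{with}\quad \pi(y|_{G_p})\ne0 .
\]

Put $\alpha=\psi_Q\delta^{-1}$ and $\alpha'=\psi_P^{-1}\delta\chi$, and let $x\in H^1(G,\KK(\alpha\Psi^{-1}))$ be the image of $y$. The character $\alpha'$ is odd. By Lemma~\ref{le:standard}(1) and (2), there is a class $x'\in H^1(G,\KK(\alpha'\Psi))$ such that
\[
\pi(y|_{G_p})\cup x'|_{G_p}\ne0 .
\]
The left side is $\pi((y\cup x')|_{G_p})$. Hence $y\cup x'$ is a nonzero element of $H^2(G,V(\psi_P^{-1}\chi))\otimes_E\KK$.

On the other hand, twisting \eqref{eq:extension} by $\psi_P^{-1}\chi$ gives an exact sequence
\[
H^2(G,E(\chi))\to H^2(G,V(\psi_P^{-1}\chi))\to H^2(G,E(\alpha\alpha')),
\]
whose first term is zero by Lemma~\ref{le:standard}(3). The second map is therefore injective. It sends $y\cup x'$ to $x\cup x'$, so $x\cup x'\ne0$ over $\KK$. Multiplying $x$ and $x'$ by nonzero elements of $\Lambda$ makes them integral, and proves the theorem. \qed

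\section{Lower bounds for the rank of the cup product}
\label{s:bounds}

We now fix a number field $K$, together with classes $x,x'$ as in Theorem~\ref{th:cup}, and put $\lambda=\alpha\alpha'$. Let $\Sigma$ consist of $p$, $\infty$ and the primes that ramify in $K$. Let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$, and let $G_n\subset G_\Sigma$ be the open subgroup fixing $K_n$. We first check that allowing this extra ramification does not kill the cup product.

\begin{lemma}
\label{le:inflation}
There is an $\OO$-linear map $\ell\colon H^2(G_\Sigma,\OO(\lambda))\to\OO$ such that $\beta=(\ell\otimes1)(x\cup x')$ is a nonzero element of $\Lambda$.
\end{lemma}

\begin{proof}
It suffices to show that inflation $H^2(G,E(\lambda))\to H^2(G_\Sigma,E(\lambda))$ is injective. By the localization sequence in \'etale cohomology, its kernel is a quotient of
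\[
\bigoplus_{q\in\Sigma\smallsetminus\{p,\infty\}}H^0(\mathbb{F}_q,E(\lambda\chi^{-1})).
\]
Since $H^2(G,E(\lambda))\ne0$, Lemma~\ref{le:standard}(3) shows that $\lambda\chi^{-1}$ has infinite order. The Frobenius element at any $q\ne p$ topologically generates an open subgroup of $\Gamma$, so $\lambda\chi^{-1}$ is nontrivial on it. Thus every summand vanishes.
\end{proof}

Write $\beta=\varpi^\mu\beta_0$, where $\beta_0$ is not divisible by $\varpi$, and let $s$ be the Weierstrass degree of $\beta_0$. The integers $d_n=[K_n:\Q]/p^{n-1}$ are at most $(p-1)[K:\Q]$. We may therefore fix $m$ such that
\[
d_n\varpi^\mu\ne0\ \text{ in }\ R=\OO/\varpi^m\qquad\text{for all $n$.}
\]
Let $\gamma_n$ be a topological generator of $\Gal(\Q(\mu_{p^\infty})/\Q(\mu_{p^n}))$. For the rest of this section, we take $n$ so large that $\alpha(\gamma_n)\equiv\alpha'(\gamma_n)\equiv1\pmod{\varpi^m}$. Then $R(\alpha)$, $R(\alpha')$ and $R(\lambda)$ are trivial $G_n$-modules.

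Let
\[
M_n=H^1(G_n,\OO)\otimes_\OO R\subseteq H^1(G_n,R).
\]
This is a free $R$-module, whose rank is the number of independent $\Z_p$-extensions of $K_n$. The Leopoldt defect is bounded in the cyclotomic tower, by Iwasawa's theorem on the weak Leopoldt conjecture \cite[Ch.~X, \S3]{NSW}. Hence
\begin{equation}
\label{eq:leopoldt}
\operatorname{rank}_R M_n\le r_2(K_n)+C_0
\end{equation}
for a constant $C_0$ independent of $n$.

Since $G_\Sigma$ has $p$-cohomological dimension at most two, $H^2(G_\Sigma,R(\lambda))=H^2(G_\Sigma,\OO(\lambda))\otimes R$. We can thus define a bilinear form
\[
B_n\colon M_n\times M_n\to R,\qquad B_n(a,b)=\ell\bigl(\cores(a\cup b)\bigr),
\]
where $\cores\colon H^2(G_n,R(\lambda))\to H^2(G_\Sigma,R(\lambda))$ is the corestriction.

For a bilinear pairing $B$ between finite free $R$-modules, let $\rk B$ be the number of its nonzero elementary divisors. Equivalently, $\rk B$ is the minimal number of generators of the image of its matrix. This number is subadditive in $B$, and does not increase when $B$ is pulled back along linear maps.

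\begin{lemma}
\label{le:rank}
We have $\rk B_n\ge p^{n-1}-s$.
\end{lemma}

\begin{proof}
Let $A=\Lambda/(\varpi^m,\gamma_n-1)$. This is the group ring over $R$ of a cyclic group of order $p^{n-1}$. Let $\varepsilon\colon A\to R$ be the coefficient of the identity. For $f,g\in A$, put
\[
a_f=\varepsilon_*\res(fx),\qquad b_g=\varepsilon_*\res(gx')\qquad\text{in }H^1(G_n,R),
\]
where $x$ and $x'$ have been reduced to $A$ and $\res$ is restriction to $G_n$.

These classes lie in $M_n$. Indeed, $\Lambda'=\Lambda/(\gamma_n-\alpha(\gamma_n))$ is a quotient of $\Lambda(\alpha\Psi^{-1})$ on which $G_n$ acts trivially. It is free over $\OO$, and $\Lambda'/\varpi^m=A$. So the functional $u\mapsto\varepsilon(fu)$ lifts to a $G_n$-equivariant map $\Lambda'\to\OO$, and applying this map to $\res x$ gives a lift of $a_f$ to $H^1(G_n,\OO)$. The same argument applies to $b_g$, using $\Lambda/(\alpha'(\gamma_n)\gamma_n-1)$.

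Next, consider the $G_n$-equivariant map
\[
\phi\colon A(\alpha\Psi^{-1})\otimes_R A(\alpha'\Psi)\to R(\lambda),\qquad
u\otimes v\mapsto\varepsilon(u)\varepsilon(v).
\]
On the cohomology of $G_\Sigma$, the composite $\cores\circ\phi_*\circ\res$ is induced by the sum of the conjugates of $\phi$. That sum sends $u\otimes v$ to
\[
\sum_{\sigma\in G_\Sigma/G_n}\varepsilon\bigl(\Psi(\sigma)u\bigr)\,\varepsilon\bigl(\Psi(\sigma)^{-1}v\bigr)=d_n\,\varepsilon(uv).
\]
It follows that
\[
B_n(a_f,b_g)=d_n\,\varepsilon(fg\beta)=d_n\varpi^\mu\,\varepsilon(fg\beta_0).
\]

The pairing $\varepsilon(fg)$ on $A$ is perfect. Multiplication by $\beta_0$ on $A/\varpi\cong(\OO/\varpi)[T]/(T^{p^{n-1}})$ has rank at least $p^{n-1}-s$. So the pairing $\varepsilon(fg\beta_0)$ has at least $p^{n-1}-s$ elementary divisors that are units. As $d_n\varpi^\mu\ne0$ in $R$, the lemma follows.
\end{proof}

\section{Application to free pro-$p$ extensions}
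\label{s:application}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Each $\rho(K_n)$ is finite, so we may assume that $n$ is as large as in \S\ref{s:bounds}. Let $F$ be a free pro-$p$ group of rank $\rho$ that is a Galois group over $K_n$.

As observed in \cite{Yam}, the corresponding extension is unramified outside $p$. To see this, let $J\subset F$ be an inertia group at a place not above $p$. Every open subgroup $F'\supseteq J$ is free, so its abelianization is torsion-free. Since $\Z_p$-extensions are unramified outside $p$, the image of $J$ in that abelianization is trivial. Passing to the limit over $F'$ shows that $J$ has trivial abelianization, so $J=1$. Thus $F$ is a quotient of $G_n$.

The submodule $H^1(F,\OO)$ is saturated in $H^1(G_n,\OO)$. Hence $L=H^1(F,\OO)\otimes R$ is a free direct summand of $M_n$ of rank $\rho$. Since $H^2(F,R)=0$, the form $B_n$ vanishes on $L\times L$.

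Put $c=\operatorname{rank}_R M_n-\rho$, and extend a basis of $L$ to a basis of $M_n$. In this basis, the matrix of $B_n$ is the sum of a matrix with at most $c$ nonzero rows and a matrix with at most $c$ nonzero columns. So $\rk B_n\le2c$. Combining this with Lemma~\ref{le:rank} and \eqref{eq:leopoldt}, we obtain
\[
\rho\le r_2(K_n)+C_0-\tfrac12\,(p^{n-1}-s). \qedhere
\]
\end{proof}

For extensions that contain the cyclotomic tower, the constant can be removed.

\begin{corollary}
\label{co:cyclotomic}
Let $p$ be irregular, and let $K$ be a number field containing $\mu_{p^j}$, where $j\ge1$. Let $\Omega/K$ be a free pro-$p$ extension of rank $\rho$ that contains $K(\mu_{p^\infty})$. Then
\[
\rho\le r_2(K)+1-\tfrac12\,p^{j-1}.
\]
In particular, $\rho\le r_2(K)$.
\end{corollary}

\begin{proof}
We may take $j$ to be maximal, so that $[K_n:K]=p^{n-j}$ for $n\ge j$. By Schreier's formula, $\Gal(\Omega/K_n)$ is free of rank $(\rho-1)p^{n-j}+1$. Also $r_2(K_n)=r_2(K)p^{n-j}$. Apply Theorem~\ref{th:main}, divide by $p^{n-j}$, and let $n\to\infty$.
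\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:main}]
Suppose that $p$ is irregular and that $K\supseteq\Q(\mu_p)$ satisfies Leopoldt's conjecture. A free pro-$p$ extension of rank $r_2(K)+1$ would contain a $\Z_p^{r_2(K)+1}$-extension, and hence every $\Z_p$-extension of $K$. In particular it would contain $K(\mu_{p^\infty})$, which contradicts Corollary~\ref{co:cyclotomic}. By Brumer's theorem \cite{Bru}, this applies to all abelian $K\supseteq\Q(\mu_p)$, including the fields $\Q(\mu_{p^n})$.

If $p$ is regular, the maximal pro-$p$ extension of $\Q(\mu_p)$ unramified outside $p$ is free of rank $(p+1)/2$, and it contains $\Q(\mu_{p^n})$. By Schreier's formula, it is free of rank $r_2+1$ over that field.
\end{proof}

\end{document}
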